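\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gr}{\mathrm{Gr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Centralizers of Anosov diffeomorphisms]{Arithmeticity in the centralizers of Anosov diffeomorphisms of nilmanifolds}
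\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the smooth centralizer of an arbitrary $C^\infty$ Anosov diffeomorphism of a nilmanifold. Up to finite index, it has an arithmetic normal subgroup whose quotient is a free abelian group of partial iterates. On tori we identify the arithmetic group explicitly. As a consequence, the smooth centralizer of every Anosov diffeomorphism of an infranilmanifold is finitely presented.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The diffeomorphisms that commute with a diffeomorphism $f$ of a closed manifold $M$ form its smooth centralizer
\[
\cZ(f)=\{g\in \mathrm{Diff}^\infty(M): gf=fg\}.
\]
For a typical $f$ this group is expected to consist of the powers of $f$ \cite{Smale}. Palis and Yoccoz \cite{PY} proved this for an open and dense set of Anosov diffeomorphisms of tori. At the other extreme, the centralizer of a hyperbolic automorphism is virtually an arithmetic group. The centralizer classification problem of Damjanovi\'c, Wilkinson and Xu \cite{DWX} asks, for a given algebraic model, what can happen between these extremes.

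For an Anosov diffeomorphism of a torus with \emph{irreducible} linear part, the answer follows from the global rigidity theorem of Rodriguez Hertz and Wang \cite{RHW}: either $\cZ(f)$ is virtually cyclic, or $f$ is smoothly conjugate to its linear part. Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX} take this dichotomy as the model case of their program, and ask how far it extends to other affine maps.

The situation changes already for reducible hyperbolic matrices. Let $A$ be the product of $m\ge 3$ copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its centralizer is $\GL_m(\cO)$, where $\cO=\Z[\frac{1+\sqrt5}2]$. If $f$ is Anosov with linear part $A$, then $\cZ(f)$ is a subgroup of $\GL_m(\cO)$ containing $A$. Many such subgroups are not finitely generated, and many are \emph{thin}, that is, of infinite index in the integer points of their Zariski closure. Examples of both kinds lie in $\langle A\rangle\cdot \GL_{m-1}(\cO)$, where a rank-one factor prevents the use of \cite{RHW}. Thus the classification problem for Anosov diffeomorphisms includes the following questions.
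\begin{enumerate}
\item Is $\cZ(f)$ always finitely generated, or even finitely presented?
\item Which non-abelian groups occur? For instance, can the extra symmetries of $f$ form a thin free group?
\end{enumerate}

In this paper we answer the first question affirmatively on all infranilmanifolds, and hence for all known Anosov diffeomorphisms. For the second, we show that on a nilmanifold $\cZ(f)$ is virtually arithmetic apart from an abelian quotient, and on a torus we compute the arithmetic group. There is no assumption of irreducibility, semisimplicity or volume preservation, and $f$ need not be close to its linear part.

\subsection{Setting and main results}

Let $X=G/\Gamma$ be a compact nilmanifold, with $G$ simply connected. Let $f$ be a $C^\infty$ Anosov diffeomorphism of a smooth manifold $M$ homeomorphic to $X$. By the theorem of Franks and Manning \cite{Franks,Manning}, there are a hyperbolic automorphism $A$ of $X$ and a homeomorphism $h:X\to M$ with $f\circ h=h\circ A$. Put
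\[
\Lambda=\{B\in \Aut(\Gamma): BA=AB,\ hBh^{-1}\in \mathrm{Diff}^\infty(M)\}.
\]
Homeomorphisms commuting with $A$ are affine \cite{Walters}, and they permute the finitely many fixed points of $A$. So $B\mapsto hBh^{-1}$ identifies $\Lambda$ with a subgroup of finite index in $\cZ(f)$.

\begin{thm}\label{main}
There is a connected, rational, $\Lambda$-invariant normal subgroup $W$ of $G$ with the following properties.
\begin{enumerate}
\item The kernel $\Lambda_W$ of the action of $\Lambda$ on $G/W$ contains every element of $\Aut(\Gamma)$ that lies in its Zariski closure. In particular, $\Lambda_W$ is an arithmetic group.
\item The group $G/W$ is a direct product $Q_1\times\dots\times Q_\ell$ of rational $A$-invariant subgroups, $\ell\ge0$, and a finite-index subgroup of $\Lambda$ acts on each $Q_i$ by powers of $A$.
\end{enumerate}
Hence a finite-index subgroup $\Lambda'$ of $\cZ(f)$ fits into an exact sequence
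\[
1\to \Lambda_W\to \Lambda'\to \Z^k\to 1,\qquad k\le \ell .
\]
\end{thm}

We call the maps $A^{n_1}\times\dots\times A^{n_\ell}$ in (2) \emph{partial iterates}. They cannot be avoided, since a product $f_1\times f_2$ commutes with all the maps $f_1^{n_1}\times f_2^{n_2}$.

\begin{cor}\label{fp}
The smooth centralizer of a $C^\infty$ Anosov diffeomorphism of an infranilmanifold is finitely presented.
\end{cor}

Now let $X=\T^d$. For a rational subspace $W\subset\R^d$, write $\T_W$ for the corresponding subtorus. The translations of $\T^d$ act on $M$ by the homeomorphisms
\[
\tau_w(p)=h(h^{-1}(p)+w).
\]
In this case $\Lambda_W$ is determined by two subspaces, which record the directions in which the conjugacy is smooth.

\begin{thm}\label{torus}
Suppose $X=\T^d$. Let $W$ be the largest rational subspace for which the action $\tau$ of $\T_W$ is smooth. Let $E$ be the smallest rational subspace for which the map $M\to\T^d/\T_E$ induced by $h^{-1}$ is smooth. Then Theorem \ref{main} holds with this $W$, and:
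\begin{enumerate}
\item $\Lambda_W=\{B\in \GL_d(\Z): BA=AB,\ (B-I)E=0,\ (B-I)\R^d\subset W\}$.
\item Let $q_j^{s_j}$ be the distinct elementary divisors of $A$ over $\Q$, with $q_j$ irreducible. Let $m_j$ be their multiplicities, and let $\cO_j$ be the ring of integers of $\Q[t]/(q_j)$. There are integers $0\le r_j\le m_j$ such that $\Lambda_W$ has a finite-index subgroup $\Delta\ltimes \Upsilon$, where $\Upsilon$ is finitely generated nilpotent and $\Delta$ is isomorphic to a finite-index subgroup of $\prod_j\GL_{r_j}(\cO_j)$.
\end{enumerate}
\end{thm}

So in a given homotopy class the reductive part $\Delta$ takes only finitely many values up to commensurability. In the example above these are the groups $\GL_r(\cO)$ with $0\le r\le m$, and all of them occur (Section \ref{example}).

\begin{cor}\label{alternative}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of a torus. Either $\cZ(f)$ is virtually polycyclic, or it contains a finite-index subgroup of $\SL_2(\cO_{\Q(\lambda)})$ for some eigenvalue $\lambda$ of the linear part of $f$.
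\end{cor}

Since $\lambda$ is a unit of infinite order, the latter group is a lattice of higher rank. For instance, if $F$ is a non-abelian free group or a hyperbolic surface group, then $\cZ(f)$ is never commensurable with $\Z\times F$.

\subsection{Some history and further questions}

Two lines of earlier work lead to these results.

The first concerns centralizers. Bonatti, Crovisier and Wilkinson \cite{BCW} proved that they are generically trivial in the $C^1$ topology. Algebraic descriptions of centralizers on tori were given by Plykin \cite{Plykin} and by Baake and Roberts \cite{BR}. Classifications covering all perturbations of a model in a given class were obtained for certain partially hyperbolic maps by Damjanovi\'c, Wilkinson and Xu \cite{DWX} and by Sandfeldt \cite{Sandfeldt}. The toral models in these two papers are built from irreducible matrices, whose centralizers are abelian.

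The second concerns Anosov actions of $\Z^k$. In the absence of rank-one factors, local rigidity is due to Katok and Spatzier \cite{KS}. Global rigidity on nilmanifolds is due to Fisher, Kalinin and Spatzier \cite{FKS} and, assuming only one Anosov element, to Rodriguez Hertz and Wang \cite{RHW}. Spatzier and Vinhage \cite{SV} allow rank-one factors in their structure theorem for totally Cartan actions, where the coarse Lyapunov foliations are one-dimensional. Damjanovi\'c and Zhang \cite{DZ} recently proved that a smooth rank-one factor persists under perturbation if some element is trivial on the factor and Anosov on the fibers. They also announce a forthcoming result on regularity of the conjugacy transverse to a factor, under an exponential mixing hypothesis, and they note that existing results do not cover an example with a unipotent symmetry. A description of the whole centralizer has to allow unipotent symmetries, several rank-one factors, and non-abelian groups.

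Our proof does not use these rigidity theorems, but it borrows several known ideas. The function spaces of Section \ref{sec:poly} are a coordinate-free form of the non-stationary normal forms of Guysinsky and Katok \cite{GK}, in the non-uniform version of Kalinin and Sadovskaya \cite{KalSad} and of Melnick \cite{Melnick}, who also works with jets. The use of a Weyl chamber wall to produce translations comes from \cite{KS}. The regularity argument in Section \ref{sec:criterion} is a variant of the bootstrap of de la Llave \cite{dlL}. Recurrence is played against algebraicity as in the ergodic proofs of the Borel density theorem \cite{Furstenberg,Dani}.

The following questions are not settled here.
\begin{enumerate}
\item Given $A$, exactly which pairs $(E,W)$ and which groups of partial iterates are realized by some $f$?
\item Is the centralizer of a transitive Anosov diffeomorphism of an arbitrary closed manifold finitely generated? A counterexample would have no algebraic model.
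\item Does Corollary \ref{fp} hold for the $C^r$ centralizer when $1\le r<\infty$?
\end{enumerate}

\subsection{Organization and outline of the proof}

Section \ref{sec:prelim} fixes notation and states the results that we quote.

In Section \ref{sec:poly} we attach to each stable or unstable leaf a finite-dimensional space of smooth functions. Pulling these back by $h$ gives spaces $P^s(x)$ and $P^u(x)$ of continuous functions on the stable and unstable subgroups of $G$. An automorphism commuting with $A$ lies in $\Lambda$ exactly when it preserves these two families almost everywhere.

In Section \ref{sec:dyn} we show that each $B\in\Lambda$ forces $P^s$ and $P^u$ to be invariant under a normal subgroup $W_B$, modulo which a power of $B$ is a partial iterate. This is an induction along a flag of subgroups. Invariance along one subgroup makes the functions polynomial along it. A suitable Weyl chamber wall then acts algebraically on their restrictions to the next subgroup, and recurrence gives invariance there.

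In Section \ref{sec:arith} we pass to the whole group $\Lambda$. The functions are polynomial along a subgroup $W$ containing every $W_B$. For an automorphism that is trivial on $G/W$, smoothness is therefore a Zariski closed condition, and the main results follow.

\section{Setting and preliminaries}\label{sec:prelim}

\subsection{Nilmanifolds and their automorphisms}

We refer to \cite[Chapter II]{Rag} and \cite[Chapter 6]{Segal} for the facts in this paragraph. The set $\log\Gamma$ spans a lattice in the Lie algebra $\fg$ of $G$, which gives $\fg$ a rational structure. A connected subgroup is \emph{rational} if its Lie algebra is rational, or equivalently if it meets $\Gamma$ in a lattice. Automorphisms of $\Gamma$ extend uniquely to $G$, and we identify them with their derivatives. In this way $\Aut(\Gamma)$ is an arithmetic subgroup of $\Aut(\fg)$.

Subgroups of $G$ are connected unless stated otherwise, and their Lie algebras are denoted by the corresponding gothic letters. A \emph{polynomial} on a subgroup is a polynomial in exponential coordinates. We write $G^s$ and $G^u$ for the subgroups contracted by $A$ and $A^{-1}$, and $N^s=N\cap G^s$ for a subgroup $N$. The space $X$ carries its Haar probability measure, and $\mu$ is the image of this measure under $h$. Hyperbolic automorphisms of nilmanifolds are ergodic for Haar measure.

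Let $F$ be a measurable map from $X$ to a second countable Hausdorff space. The elements $g\in G$ such that $F(gx)=F(x)$ for almost every $x$ form a closed, possibly disconnected, subgroup. If it contains $N$, we call $F$ \emph{$N$-invariant}. For a rational normal subgroup $N$, this means that $F$ agrees almost everywhere with a map defined on the nilmanifold $X/N=G/N\Gamma$.

\begin{lem}\label{hull}
If $F$ is invariant under a normal subgroup $N$, then it is invariant under the smallest rational normal subgroup containing $N$.
\end{lem}

\begin{proof}
For a normal subgroup, left and right invariance are equivalent. So the lift of $F$ to $G$ is invariant under right translation by $\overline{N\Gamma}$. The identity component of this group contains $N$ and meets $\Gamma$ in a lattice. It is normalized by $\Gamma$, and hence by $G$.
\end{proof}

\subsubsection{A concrete example}\label{example}

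Let $A_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $0\le r\le m$. On $\T^{2(m-r)}$ let $f_2=A_0^{\times(m-r)}\circ\sigma$, where $\sigma(x)_i=x_i+\epsilon\sin 2\pi x_i$ and $\epsilon>0$ is small. Put $f=A_0^{\times r}\times f_2$, so that $h$ is the identity on the first factor.

The Jacobian of $f_2$ attains its maximum only at the fixed point $0$. If $w\ne0$ is a torsion point of the second factor, then $\tau_w$ commutes with a power of $f_2$ and moves $0$ to another periodic point. That point has a smaller average Jacobian, so $\tau_w$ is not a diffeomorphism. Therefore the subspace $W$ of Theorem \ref{torus} is $\R^{2r}\times\{0\}$. The group $\Lambda_W$ contains $\GL_r(\cO)\times\{I\}$, and restriction to $W$ maps it onto $\GL_r(\cO)$ with unipotent kernel. So its reductive part is $\GL_r(\cO)$.

\subsection{Stable leaves and regularity}\label{sec:charts}

The maps $h$ and $h^{-1}$ are H\"older continuous \cite[Theorem 19.1.2]{KH}. For each $x\in X$, the map $v\mapsto h(vx)$ is a homeomorphism from $G^s$ onto the stable leaf $\cW^s(h(x))$. We write $\cW^s(p,R)$ for the ball of radius $R$ around $p$ in its stable leaf.

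Choose a smooth metric and constants $\kappa<1<L$ with
\[
\|Df|_{E^s}\|<\kappa,\qquad \|Df^{-1}|_{E^u}\|<\kappa,\qquad \|Df^{\pm1}\|<L .
\]
We use the exponential maps of the stable leaves as charts, on balls of a small radius $\delta$. These charts depend continuously on the base point in every $C^r$ topology. In the charts at $p$ and $f(p)$, the map $f$ becomes a map $f_p$ with $f_p(0)=0$, $\|Df_p\|\le\kappa$ and $\|Df_p^{-1}\|\le L$. All derivatives of $f_p^{\pm1}$ are bounded uniformly in $p$. The chain rule and induction on $r$ give
\begin{equation}\label{contraction}
\|f_{f^{n-1}p}\circ\dots\circ f_p\|_{C^r}\le C_r\kappa^n\qquad (n\ge1).
\end{equation}
The same holds for $f^{-1}$ on unstable leaves.

\begin{thm}[Journ\'e \cite{Journe}]\label{journe}
Consider two continuous transverse foliations of complementary dimensions with uniformly $C^\infty$ leaves. A continuous function that is uniformly $C^\infty$ along the leaves of both is $C^\infty$.
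\end{thm}

\subsection{Some results on Lie groups and algebraic groups}

Call a real linear map \emph{elliptic} if it is semisimple with purely imaginary eigenvalues.

\begin{thm}[Moore \cite{Moore}]\label{moore}
Let $H$ be a connected Lie group and let $Z$ lie in its Lie algebra $\mathfrak h$. Let $\mathfrak m$ be the smallest ideal such that $\mathrm{ad}\,Z$ is elliptic on $\mathfrak h/\mathfrak m$. In a unitary representation of $H$, every vector fixed by $\exp(\R Z)$ is fixed by $\exp\mathfrak m$.
\end{thm}

\begin{thm}[{see \cite[Chapter 4]{PlR}}]\label{bhc}
Arithmetic subgroups of linear algebraic $\Q$-groups are finitely presented. If $\mathbf K=\mathbf K_1\ltimes \mathbf K_2$ over $\Q$, then $\mathbf K_1(\Z)\mathbf K_2(\Z)$ has finite index in $\mathbf K(\Z)$.
\end{thm}

\begin{thm}[{Prasad and Rapinchuk \cite[Theorem 9.6]{PR}}]\label{generic}
Let $\mathbf S$ be a connected absolutely almost simple group over a number field $K$. Every Zariski dense subgroup of $\mathbf S(K)$ contains a regular semisimple element $\gamma$ of infinite order with the following property: the action of $\mathrm{Gal}(\bar K/K)$ on the characters of the maximal torus containing $\gamma$ realizes every element of the Weyl group.
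\end{thm}

The cited statement concerns finitely generated subgroups. As remarked there, in characteristic zero every Zariski dense subgroup contains a finitely generated one that is still Zariski dense.

\section{Polynomial functions on stable leaves}\label{sec:poly}

In this section we encode the smooth structure of the leaves by finite-dimensional spaces of functions, and we show that these spaces determine $\Lambda$.

\subsection{Functions of bounded growth}

\begin{defi}
Let $\cP^s(p)$ be the space of $C^\infty$ functions $\varphi:\cW^s(p)\to\R$ such that, for all $r\ge0$ and $R>0$,
\begin{equation}\label{growth}
\limsup_{n\to\infty}\frac1n\log\|\varphi\circ f^{-n}\|_{C^r(\cW^s(f^np,R))}\le\log L .
\end{equation}
Define $\cP^u(p)$ in the same way, with $f^{-1}$ in place of $f$.
\end{defi}

A fixed power of $f$ maps stable balls of radius $R$ into stable balls of radius $\delta$. So it is enough to check \eqref{growth} for $R=\delta$. For a toral automorphism, $\cP^s(p)$ is a space of polynomials of bounded weighted degree.

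\begin{prop}\label{spaces}
The spaces $\cP^s(p)$ have the following properties.
\begin{enumerate}
\item The space $\cP^s(p)$ depends only on the leaf $\cW^s(p)$. Its dimension is at most a constant $D$.
\item Let $g$ be a diffeomorphism that maps stable leaves to stable leaves. Suppose the maps $f^ngf^{-n}$, $n\ge0$, are bounded in every $C^r$ norm. Then $\varphi\circ g\in\cP^s(p)$ for every $\varphi\in\cP^s(g(p))$.
\item For $\mu$-almost every $p$, the differentials at $p$ of the functions in $\cP^s(p)$ span the dual of $E^s(p)$. On a set of full measure, $\cP^s(p)$ has a basis depending measurably on $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Forward orbits in one stable leaf are asymptotic, which gives the first claim of (1). Part (2) follows from $\varphi\circ g\circ f^{-n}=(\varphi\circ f^{-n})\circ(f^ngf^{-n})$.

Fix $b\ge1$ with $L\kappa^{b+1}<1$. Let $J(p)$ be the space of $b$-jets at $p$ of functions on $\cW^s(p)$. If $\varphi\in\cP^s(p)$ has zero $b$-jet, then for every $q\in\cW^s(p)$ and small $\epsilon>0$, Taylor's formula gives
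\[
|\varphi(q)|=|(\varphi\circ f^{-n})(f^nq)|\le C(Le^\epsilon)^n\kappa^{(b+1)n}\to0 .
\]
So $\cP^s(p)$ injects into $J(p)$, which proves (1).

Composition with $f^{-1}$ defines a continuous invertible linear cocycle $\mathcal L:J(p)\to J(fp)$. Let $J_0(p)$ be the space of jets whose forward Lyapunov exponent is at most $\log L$. The image of $\cP^s(p)$ lies in $J_0(p)$, and we claim that it equals $J_0(p)$.

Take $j_0\in J_0(p)$. Put $p_n=f^np$, and view $j_n=\mathcal L^nj_0$ as a polynomial of degree at most $b$ in the chart at $p_n$. The function $d_n=j_{n+1}\circ f_{p_n}-j_n$ has zero $b$-jet at the origin, and $\|d_n\|_{C^r}\le C_{r,\epsilon}(Le^\epsilon)^n$ for all $r$ and $\epsilon>0$. For $n\ge m$ let $f_{m,n}=f_{p_{n-1}}\circ\dots\circ f_{p_m}$. On the image of $f_{m,n}$, the $i$-th derivative of $d_n$ gains a factor $\kappa^{(b+1-i)(n-m)}$ when $i\le b$. In the chain rule for $d_n\circ f_{m,n}$, this derivative is multiplied by $i$ derivatives of $f_{m,n}$. By \eqref{contraction},
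\[
\|d_n\circ f_{m,n}\|_{C^r}\le C_{r,\epsilon}(Le^\epsilon)^n\kappa^{(b+1)(n-m)} .
\]
Hence $\varphi_m=j_m+\sum_{n\ge m}d_n\circ f_{m,n}$ converges in every $C^r$ norm, and $\|\varphi_m\|_{C^r}\le C_{r,\epsilon}(Le^\epsilon)^m$. Since $\varphi_{m+1}\circ f_{p_m}=\varphi_m$, the functions $\varphi_m\circ f^m$ glue to a function on the whole leaf. It lies in $\cP^s(p)$ and has jet $j_0$. This proves the claim. The formula for $\varphi_m$ also turns a measurable basis of $J_0(p)$ into a measurable basis of $\cP^s(p)$.

By the Oseledets theorem, $J(p)=J_0(p)\oplus J_1(p)$ for almost every $p$, where $L^n\|\mathcal L^{-n}j\|\to0$ for all $j\in J_1(p)$. The differential of $\mathcal L^{-n}j$ is $dj\circ Df^n$, whose norm is at least $L^{-n}\|dj\|$. So $dj=0$ for $j\in J_1(p)$, and the differentials of the jets in $J_0(p)$ fill the dual of $E^s(p)$.
\end{proof}

We now transfer these spaces to $X$. For a subgroup $U$ of $G$, give $C(U)$ the topology of locally uniform convergence. Let $\Gr(U)$ be the set of finite-dimensional subspaces of $C(U)$, with the quotient topology from linearly independent tuples. This space is second countable and Hausdorff. For $*=s,u$ define
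\[
P^*(x)=\{v\mapsto\varphi(h(vx)):\varphi\in\cP^*(h(x))\}\in\Gr(G^*).
\]
By Proposition \ref{spaces}, applied to $f$ and $f^{-1}$, the maps $P^*$ are measurable and satisfy
\begin{align}
P^*(vx)&=\{u\mapsto\psi(uv):\psi\in P^*(x)\} &&(v\in G^*),\label{transl}\\
P^*(Bx)&=P^*(x)\circ B^{-1} &&(B\in\Lambda).\label{equiv}
\end{align}
For a subgroup $U\subset G^*$, we write $P^*|_U:X\to\Gr(U)$ for the map obtained by restricting functions to $U$.

\subsection{A criterion for smoothness}\label{sec:criterion}

The next proposition upgrades smoothness on almost every leaf to smoothness on the manifold. It holds for any $C^\infty$ Anosov diffeomorphism of a closed manifold.

\begin{prop}\label{bootstrap}
Let $\nu$ be an $f$-invariant probability measure of full support, and let $g$ be a H\"older homeomorphism commuting with $f$. Suppose that for $\nu$-almost every $p$ and $*=s,u$, the restriction of $g$ to some neighborhood of $p$ in $\cW^*(p)$ is $C^\infty$. Then $g$ is $C^\infty$.
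\end{prop}

\begin{proof}
The map $g$ sends local stable leaves into local stable leaves. Choose $\delta'<\delta$ so that, in the charts at $p$ and $g(p)$, it becomes a map $g_p$ from the ball of radius $\delta'$ into the ball of radius $\delta/L$. The maps $g_p$ are uniformly $\theta$-H\"older for some $\theta\in(0,1)$, and
\begin{equation}\label{conj}
g_p=f_{g(p)}^{-1}\circ g_{f(p)}\circ f_p .
\end{equation}
Fix $r\ge2$ with $L\kappa^r<1/4$. Let $K(p)\in[0,\infty]$ be the Lipschitz constant of $D^{r-1}g_p$, with $K(p)=\infty$ if this derivative does not exist. Since $g_p$ depends continuously on $p$ in the $C^0$ topology, $K$ is lower semicontinuous.

We first check that $K$ is finite almost everywhere. Let $Z_k$ be the closed set of points $p$ for which $D^{r-1}g_p$ exists and is $k$-Lipschitz on the ball of radius $1/k$. Almost every $p$ lies in some $Z_k$ and returns to it infinitely often. For a large return time $n$, the map $f^n$ sends $\cW^s(p,\delta')$ into $\cW^s(f^np,1/k)$. Then $g=f^{-n}gf^n$ shows that $K(p)<\infty$.

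Next, interpolation between the $C^\theta$ and $C^{r-1,1}$ norms gives
\[
\|D^jg_p\|_{C^0}\le C(1+K(p))^{(j-\theta)/(r-\theta)}\qquad(1\le j<r).
\]
Suppose $K(fp)<\infty$, and differentiate \eqref{conj} $r$ times. The only term containing $D^rg_{f(p)}$ has norm at most $L\kappa^rK(fp)$. Every other term is bounded by a constant times a product $\prod_{i=1}^m\|D^{j_i}g_{f(p)}\|_{C^0}$, where $1\le j_i<r$ and $\sum j_i\le r$. For such a product $\sum(j_i-\theta)<r-\theta$. So there are $\beta<1$ and $C,C'$, independent of $p$, with
\[
K(p)\le\tfrac14K(fp)+C(1+K(fp))^\beta\le\tfrac12K(fp)+C'.
\]
Iterating gives $K(p)\le2^{-n}K(f^np)+2C'$. By Poincar\'e recurrence, $\liminf_nK(f^np)<\infty$ almost everywhere. Thus $K\le2C'$ on a dense set, and by lower semicontinuity everywhere.

As $r$ can be arbitrarily large, $g$ is uniformly $C^\infty$ along stable leaves. The same argument with $f^{-1}$ treats unstable leaves, and Theorem \ref{journe} finishes the proof.
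\end{proof}

\begin{cor}\label{criterion}
Let $B\in\Aut(\Gamma)$ commute with $A$. If $P^*(Bx)=P^*(x)\circ B^{-1}$ for almost every $x$ and $*=s,u$, then $B\in\Lambda$.
\end{cor}

\begin{proof}
The homeomorphism $g=hBh^{-1}$ is H\"older, commutes with $f$ and preserves $\mu$. For almost every $p$, Proposition \ref{spaces}(3) gives functions $\varphi_i\in\cP^*(g(p))$ that are local coordinates on the leaf at $g(p)$. By hypothesis $\varphi_i\circ g\in\cP^*(p)$, so $g$ is smooth on $\cW^*(p)$ near $p$. By Proposition \ref{bootstrap}, $g$ is smooth. The same applies to $B^{-1}$.
\end{proof}

\section{Dynamics in the centralizer}\label{sec:dyn}

In this section we study the effect of a single symmetry on the maps $P^s$ and $P^u$.

\begin{prop}\label{periods}
For every $B\in\Lambda$ there is a rational normal subgroup $W_B$, invariant under $A$ and $B$, such that:
\begin{enumerate}
\item $P^s$ and $P^u$ are $W_B$-invariant;
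\item $\fg/\fw_B$ is a direct sum of rational ideals, invariant under $A$ and $B$, on each of which a positive power of $B$ equals a power of $A$.
\end{enumerate}
\end{prop}

The proof is completed in Section \ref{sec:pfperiods}. We fix $B$ and write $P=P^s$. The argument for $P^u$ is the same with $A^{-1}$ in place of $A$, and it uses the same subgroup $W_B$.

\subsection{Weyl chamber walls and the subgroup \texorpdfstring{$W_B$}{WB}}

The real points of the Zariski closure of $\langle A,B\rangle$ form an abelian Lie group with finitely many components. So there are $k\ge1$ and a continuous homomorphism $\rho$ from $\R^2$ into this group with
\[
\rho(1,0)=A^k,\qquad\rho(0,1)=B^k .
\]
Every subspace invariant under $A$ and $B$ is invariant under $\rho$. By the real Jordan decomposition, $\rho(ta)=\exp(tS(a))\exp(tY(a))$ for $a\in\R^2$ and $t\in\R$, where $S(a)$ is elliptic and $Y(a)$ has real eigenvalues. Both are derivations of $\fg$. They commute with $A$, $B$, $\rho$ and each other, and they preserve every $\rho$-invariant subspace.

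On an irreducible subquotient of $\rho$ we have $Y(a)=\chi(a)I$ for a linear functional $\chi$ on $\R^2$. There are finitely many such \emph{Lyapunov functionals}. None of them is zero, because $A$ is hyperbolic.

For $a\ne0$, let $N_a$ be the smallest rational normal subgroup whose Lie algebra contains $Y(a)\fg$. It depends only on the line $\R a$, and it is invariant under $A$ and $B$.

\begin{lem}\label{walls}
There are only finitely many lines $\R a_1,\dots,\R a_l$ for which $N_i:=N_{a_i}$ differs from $G$. Each of them contains some $n_i\in\Z^2\setminus\{0\}$ such that $\rho(n_i)$ is trivial on $G/N_i$. Put
\[
W_B=\bigcap_iN_i,\qquad G_i=\bigcap_{j\ne i}N_j,
\]
where an empty intersection means $G$. Then $G/W_B$ is the direct product of the groups $G_i/W_B\cong G/N_i$.
\end{lem}

\begin{proof}
Suppose $N_a\ne G$. Since $Y(a)$ vanishes on $\fg/\fn_a$, every Lyapunov functional of this quotient has kernel $\R a$. This leaves finitely many lines. Moreover $\rho(\R a)$ is bounded on $\fg/\fn_a$. The infinitely many points $n\in\Z^2$ within distance $1$ of $\R a$ therefore give a bounded set of maps $\rho(n)$ of $\fg/\fn_a$. These maps preserve a lattice, so two of them coincide. Thus some $n\ne0$ acts trivially on $\fg/\fn_a$. The Lyapunov functionals of the quotient vanish at $n$, so $n\in\R a$.

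The operator $\prod_{j\ne i}(\rho(n_j)-I)$ vanishes on $\fg/\fg_i$. It is invertible on $\fg/\fn_i$, where each $\rho(n_j)$ with $j\ne i$ is hyperbolic. Hence $\fg=\fg_i+\fn_i$. So the injection $\fg/\fw_B\to\bigoplus_i\fg/\fn_i$ maps $\fg_i/\fw_B$ onto the $i$-th summand.
\end{proof}

Since $A$ is hyperbolic, the second coordinate of each $n_i$ is non-zero. So $W_B$ satisfies part (2) of Proposition \ref{periods}.

\subsection{Invariance and polynomials}

\begin{defi}
We say that $P$ is \emph{polynomial along} a subgroup $U\subset G^s$ if the following holds for almost every $x$. For all $\psi\in P(x)$ and $v\in G^s$, the function $u\mapsto\psi(uv)$ is a polynomial on $U$ of degree less than $D$.
\end{defi}

\begin{lem}\label{invpoly}
Let $U\subset G^s$ be invariant under a positive power of $A$. If $P|_U$ is $U$-invariant, then $P$ is polynomial along $U$.
\end{lem}

\begin{proof}
By \eqref{transl} and Fubini's theorem, for almost every $x$ the space $P(x)|_U$ is preserved by right translation by almost every element of $U$. By continuity it is preserved by all of $U$. Let $\pi_x$ be the resulting representation of $\fu$. Let $\omega(x)$ be the maximum of the spectral radius of $\pi_x(Z)$ over unit vectors $Z\in\fu$.

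Suppose $A^m$ preserves $U$. By \eqref{equiv}, the operators $\pi_{A^{mn}x}(A^{mn}Z)$ and $\pi_x(Z)$ are conjugate. Since $A$ contracts $\fu$, we get $\omega(A^{mn}x)\to\infty$ whenever $\omega(x)>0$. By Poincar\'e recurrence, $\omega=0$ almost everywhere. So each $\pi_x(Z)$ is nilpotent, and for $\psi\in P(x)|_U$,
\[
\psi(\exp Z)=\sum_{j<D}\frac1{j!}(\pi_x(Z)^j\psi)(e).
\]
This is the assertion for $v=e$. By \eqref{transl} and Fubini's theorem, for almost every $x$ it holds for almost every $v$. By continuity it then holds for every $v$.
\end{proof}

For a normal subgroup $U'$ of $U\subset G^s$, let $\Aut(U,U')$ be the group of automorphisms of $U$ that preserve $U'$ and induce the identity on $U/U'$.

\begin{lem}\label{algebraic}
Suppose $P$ is polynomial along $U'$. Then for almost every $x$:
\begin{enumerate}
\item the stabilizer of $P(x)|_U$ in $\Aut(U,U')$ is Zariski closed;
\item if $Y$ is a derivation of $\fu$ with real eigenvalues and $Y\fu\subset\fu'$, then $P(x)|_U\circ\exp(-tY)$ converges in $\Gr(U)$, as $t\to\infty$, to a space fixed by $\exp(\R Y)$.
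\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi\in P(x)|_U$. For $u\in U'$ and $v\in U$ write $\psi(uv)=\sum_im_i(u)c_i(v)$, where the $m_i$ are monomials on $U'$ and the $c_i$ are continuous. For $\alpha\in\Aut(U,U')$ we have $\alpha(v)v^{-1}\in U'$, so
\[
\psi(\alpha(v))=\sum_im_i(\alpha(v)v^{-1})\,c_i(v).
\]
Each $m_i(\alpha(v)v^{-1})$ is a polynomial in $\log v$ and the matrix entries of $\alpha$. Thus $\psi\circ\alpha$ stays in a fixed finite-dimensional subspace of $C(U)$, and its coordinates are polynomials in $\alpha$. This gives (1).

In (2) we have $\exp(tY)\in\Aut(U,U')$. The Pl\"ucker coordinates of $P(x)|_U\circ\exp(-tY)$ are therefore linear combinations of functions $t^je^{\lambda t}$ with $\lambda$ real. The dominant term gives the limit, and the limit of an orbit of a flow is a fixed point.
\end{proof}

\subsection{Recurrence along a wall}

The next lemma is the inductive step.

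\begin{lem}\label{step}
Let $U'\subset U\subset G^s$ be $\rho$-invariant subgroups with $U'$ normal in $U$. Let $a\in\R^2\setminus\{0\}$ satisfy $Y(a)\fu\subset\fu'$. If $P$ is polynomial along $U'$, then $P|_U$ is $N_a$-invariant.
\end{lem}

\begin{proof}
Write $F=P|_U$ and $Y=Y(a)$. Consider the suspension
\[
\widetilde X=(G\rtimes_\rho\R^2)/(\Gamma\rtimes_\rho\Z^2).
\]
It is the quotient of $\R^2\times X$ by the relations $(s+n,x)\sim(s,\rho(n)x)$, $n\in\Z^2$. An element $g\in G$ acts on it by $(s,x)\mapsto(s,\rho(-s)(g)\,x)$. Let $T$ be the closure of $\exp(\R S(a))$, which is a compact torus of automorphisms. The connected Lie group $H=(G\rtimes_\rho\R^2)\times T$ acts on $\widetilde X\times T$ and preserves its Haar probability measure.

By \eqref{equiv}, the formula
\[
\widetilde F(s,x,\sigma)=F(x)\circ\rho(-s)\circ\sigma
\]
defines a measurable map $\widetilde X\times T\to\Gr(U)$. Let $\phi_t$ be the action of the one-parameter subgroup $t\mapsto(ta,\exp(tS(a)))$ of $H$. Then
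\[
\widetilde F(\phi_tz)=\widetilde F(z)\circ\exp(-tY).
\]
By Lemma \ref{algebraic}(2), for almost every $z$ the right side converges as $t\to\infty$ to a space fixed by $\exp(\R Y)$. By Poincar\'e recurrence, it also converges to $\widetilde F(z)$ along a sequence $t_j\to\infty$. So $\widetilde F(z)$ is itself fixed, and $\widetilde F$ is invariant under $\phi_t$.

The generator of $\phi_t$ acts on the ideal $\fg$ of the Lie algebra of $H$ by $S(a)+Y$. Hence the ideal $\mathfrak m$ of Theorem \ref{moore} contains $Y\fg$. Apply that theorem to the indicator functions of the sets $\widetilde F^{-1}(O)$, where $O$ runs over a countable base of $\Gr(U)$. It shows that $\widetilde F$ is invariant under the smallest normal subgroup $N$ of $G$ whose Lie algebra contains $Y\fg$. Since $N$ is $\rho$-invariant, $F$ is $N$-invariant by Fubini's theorem. Lemma \ref{hull} gives invariance under $N_a$.
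\end{proof}

\subsection{Descent to a factor}

When $G/W_B$ has several factors, we need one more fact. It is a form of the principle that a relatively weakly mixing extension carries no new invariant sections of projective bundles; compare \cite{Zimmer}. We give a direct proof.

\begin{lem}\label{descent}
Let $N$ be an $A$-invariant rational normal subgroup. Suppose that for almost every $y\in X/N$, some finite-dimensional subspace of $C(G^s)$ contains $P(x)$ for almost every $x$ in the fiber over $y$. Then $P$ is $N$-invariant.
\end{lem}

\begin{proof}
By ergodicity, $\dim P(x)$ is almost everywhere equal to a constant $m$. Let $\Pi(x)$ be the line in $C((G^s)^m)$ spanned by the function $\det(\psi_i(v_j))$, where $\psi_1,\dots,\psi_m$ is a basis of $P(x)$. This line determines $P(x)$. The line $\Pi(Ax)$ is its image under a fixed invertible linear map. On almost every fiber, almost all of these lines lie in a finite-dimensional space.

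Let $X_j$ be the fiber product of $j$ copies of $X$ over $X/N$. It is a nilmanifold, with group $\{(g_1,\dots,g_j)\in G^j:g_1N=\dots=g_jN\}$. The diagonal action of $A$ on it is hyperbolic, hence ergodic. So the lines $\Pi(x_1),\dots,\Pi(x_j)$ are either independent almost everywhere on $X_j$ or dependent almost everywhere. By hypothesis there is a largest $j$ for which they are independent.

For this $j$ and almost every point of $X_{j+2}$, any $j$ of the $j+2$ lines are independent, and any $j+1$ are dependent. Thus they lie in one $j$-dimensional space, in which the first $j+1$ lines form a projective frame. The projective coordinates of $\Pi(x_{j+2})$ in this frame are an $A$-invariant function on $X_{j+2}$, so they are constant. Therefore $\Pi(x_{j+2})$ is almost surely determined by $x_1,\dots,x_{j+1}$. By Fubini's theorem, $\Pi$ is essentially constant on almost every fiber.
\end{proof}

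\subsection{Proof of Proposition \ref{periods}}\label{sec:pfperiods}

It remains to show that $P$ is $W_B$-invariant.

\smallskip
\noindent\textbf{Step 1: $P$ is polynomial along $W_B^s$.}
Intersect $W_B^s$ with the lower central series of $G^s$, and refine the result to a composition series for $\rho$. This gives $\rho$-invariant normal subgroups
\[
\{e\}=U_0\subset U_1\subset\dots\subset U_m=W_B^s
\]
of $G^s$ such that each $\fu_{j+1}/\fu_j$ is irreducible. Clearly $P$ is polynomial along $U_0$.

Suppose $P$ is polynomial along $U_j$. Choose $a\ne0$ in the kernel of the Lyapunov functional of $\fu_{j+1}/\fu_j$, so that $Y(a)\fu_{j+1}\subset\fu_j$. By Lemma \ref{step}, $P|_{U_{j+1}}$ is $N_a$-invariant. Since $U_{j+1}\subset W_B\subset N_a$, Lemma \ref{invpoly} shows that $P$ is polynomial along $U_{j+1}$. This completes the induction.

If $l=0$, then $W_B=G$ and $U_m=G^s$. In that case the last application of Lemma \ref{step} already shows that $P$ is $G$-invariant. From now on let $l\ge1$.

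\smallskip
\noindent\textbf{Step 2: the restrictions to the groups $G_i^s$.}
We have $Y(a_i)\fg_i^s\subset\fn_i\cap\fg_i^s=\fw_B^s$. By Step 1 and Lemma \ref{step}, the map $F_i=P|_{G_i^s}$ is $N_i$-invariant. In particular we may regard it as a function of $y\in X/W_B$.

Let $\mathcal E(y)$ be the space of all $\psi\in C(G^s)$ with the following property: for every $i$ and every $v\in N_i^s$, the function $u\mapsto\psi(uv)$ on $G_i^s$ belongs to $F_i(y)$. For almost every $x$ we have $F_i(vx)=F_i(x)$ for almost every $v\in N_i^s$. By \eqref{transl} and continuity in $v$, it follows that $P(x)\subset\mathcal E(y)$, where $y$ is the image of $x$.

\smallskip
\noindent\textbf{Step 3: $\mathcal E(y)$ is finite-dimensional.}
By Lemma \ref{walls}, every element of $G^s$ is a product $u_1\cdots u_l$ with $u_i\in G_i^s$. Fix $i$, and put $c=u_1\cdots u_{i-1}$ and $c'=u_{i+1}\cdots u_l$. Then $cc'\in N_i^s$, and
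\[
\psi(cu_ic')=\psi\big((cu_ic^{-1})\,cc'\big).
\]
The group $G_i^s$ is normal in $G^s$. So for $\psi\in\mathcal E(y)$, this function of $u_i$ lies in a finite-dimensional space that depends only on $y$ and $c$. Choose a finite set $\Sigma_i(c)\subset G_i^s$ on which restriction from this space is injective.

Suppose $\psi\in\mathcal E(y)$ vanishes at the finitely many products $u_1\cdots u_l$ with $u_i\in\Sigma_i(u_1\cdots u_{i-1})$ for all $i$. Removing the constraints on $u_l,u_{l-1},\dots,u_1$ in turn, we find that $\psi=0$. So $\mathcal E(y)$ is finite-dimensional, and Lemma \ref{descent} shows that $P$ is $W_B$-invariant. \qed

\section{Arithmeticity}\label{sec:arith}

Let $W$ be the largest rational normal subgroup of $G$ under which both $P^s$ and $P^u$ are invariant. It exists because the product of two such subgroups is again one. By \eqref{equiv} it is $\Lambda$-invariant, and by Proposition \ref{periods} it contains $W_B$ for every $B\in\Lambda$. We prove Theorem \ref{main} for this $W$.

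\subsection{The action on the quotient}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Put $\mathfrak q=\fg/\fw$. For $B\in\Lambda$ and $j\ge1$, the subspaces $\ker(B^j-A^i)\subset\mathfrak q$, $i\in\Z$, are independent, because $A^i-A^{i'}$ is invertible for $i\ne i'$. Since $W_B\subset W$, Proposition \ref{periods}(2) gives $j\ge1$ such that
\begin{equation}\label{split}
\mathfrak q=\bigoplus_{i\in\Z}\ker(B^j-A^i),
\end{equation}
and each summand is a rational ideal.

Let $\bar\Lambda$ be a finite-index subgroup of the image of $\Lambda$ in $\GL(\mathfrak q)$ whose Zariski closure $\mathbf L$ is connected. We claim that $\mathbf L$ is solvable. If not, there is a surjection $\pi$ from $\mathbf L$ onto an absolutely simple adjoint group $\mathbf S$. Choose a number field $K$ over which $\pi$ and $\mathbf S$ are defined and which contains the eigenvalues of $A$. Take $B\in\bar\Lambda$ such that $\gamma=\pi(B)$ is as in Theorem \ref{generic}.

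By \eqref{split}, the eigenvalues of $B^j$ lie in $K$. For a root $\alpha$, the number $\alpha(\gamma^j)$ is an eigenvalue of $B^j$ in an algebraic representation of $\mathbf L$. It is thus a product of integer powers of eigenvalues of $B^j$, and it lies in $K$. On the other hand, some element of $\mathrm{Gal}(\bar K/K)$ acts on characters as the reflection in $\alpha$, and so sends $\alpha(\gamma^j)$ to its inverse. Hence $\alpha(\gamma^{2j})=1$ for every root $\alpha$. As $\mathbf S$ is adjoint, $\gamma$ has finite order. This contradiction proves the claim.

By the Lie--Kolchin theorem, commutators in $\bar\Lambda$ are unipotent. If $B$ is unipotent on $\mathfrak q$, then only $i=0$ can occur in \eqref{split}, so $B^j=I$ and hence $B=I$ on $\mathfrak q$. Therefore $\bar\Lambda$ is abelian. It preserves a lattice, so it is finitely generated. Each of its generators preserves the decompositions \eqref{split} of the others. The common refinement of these decompositions splits $\mathfrak q$ into rational $A$-invariant ideals $\mathfrak q_1,\dots,\mathfrak q_\ell$. Suitable powers of the generators act on every $\mathfrak q_i$ by powers of $A$, and they generate a subgroup of finite index.
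\end{proof}

\subsection{The kernel is arithmetic}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\mathbf K$ be the Zariski closure of $\Lambda_W$. It is defined over $\Q$. Its real points are automorphisms of $G$ that commute with $A$, preserve $W$ and are trivial on $G/W$. So they restrict to elements of $\Aut(G^*,W\cap G^*)$ for $*=s,u$.

An element $B\in\mathbf K(\R)\cap\Aut(\Gamma)$ preserves Haar measure and acts trivially on $X/W$. Since $P^*$ is $W$-invariant,
\begin{equation}\label{fiber}
P^*(Bx)=P^*(x)\qquad\text{for almost every }x.
\end{equation}
The group $\Lambda_W$ is countable. By \eqref{equiv} and \eqref{fiber}, for almost every $x$ it fixes the space $P^*(x)$.

By Lemma \ref{invpoly}, $P^*$ is polynomial along $W\cap G^*$. By Lemma \ref{algebraic}(1), the stabilizer of $P^*(x)$ is Zariski closed for almost every $x$. Hence all of $\mathbf K(\R)$ fixes $P^*(x)$. For any $B\in\mathbf K(\R)\cap\Aut(\Gamma)$, we conclude from \eqref{fiber} that
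\[
P^*(Bx)=P^*(x)=P^*(x)\circ B^{-1}\qquad\text{for almost every }x.
\]
By Corollary \ref{criterion}, $B\in\Lambda$. So $\Lambda_W=\mathbf K(\R)\cap\Aut(\Gamma)$, which is an arithmetic subgroup of $\mathbf K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fp}]
For nilmanifolds this follows from Theorems \ref{main} and \ref{bhc}. More generally, $\Lambda\cap\mathbf C$ is finitely presented for every algebraic subgroup $\mathbf C$ of $\GL(\fg)$. Indeed, $\Lambda_W\cap\mathbf C$ again contains every element of $\Aut(\Gamma)$ in its Zariski closure, and the quotient of $\Lambda\cap\mathbf C$ by it is finitely generated and virtually abelian.

Now let $M$ be an infranilmanifold. The maximal normal nilpotent subgroup of $\pi_1(M)$ is characteristic. It defines a finite cover $\hat M$ by a nilmanifold, to which every diffeomorphism of $M$ lifts. Let $\Phi$ be the deck group, $\hat f$ a lift of $f$, and $\hat\cZ$ the group of all lifts of elements of $\cZ(f)$. Then $\cZ(f)=\hat\cZ/\Phi$. The group $\hat\cZ$ acts by conjugation on the finite set $\Sigma=\Phi\cup\hat f\Phi$. The kernel of this action is the centralizer $\cZ(\Sigma)$ of $\Sigma$ in $\mathrm{Diff}^\infty(\hat M)$. So it suffices to prove that $\cZ(\Sigma)$ is finitely presented.

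Some power $\hat f^n$, $n\ge1$, commutes with $\Sigma$, and then $\cZ(\hat f^n)$ contains both $\Sigma$ and $\cZ(\Sigma)$. Let $\Lambda$ be the group attached to $\hat f^n$, and let $\Lambda_0\subset\Lambda$ be a subgroup of finite index that is normal in $\cZ(\hat f^n)$. The elements of $\cZ(\hat f^n)$ correspond to affine maps of $X$. Their derivatives in a right-invariant frame give a homomorphism to $\GL(\fg)$, which is injective on $\Lambda_0$. Therefore $\cZ(\Sigma)\cap\Lambda_0=\Lambda_0\cap\mathbf C$, where $\mathbf C$ is the centralizer of the image of $\Sigma$. This group has finite index in both $\cZ(\Sigma)$ and $\Lambda\cap\mathbf C$, which finishes the proof.
\end{proof}

\subsection{The case of tori}

\begin{proof}[Proof of Theorem \ref{torus}]
We keep the subspace $W$ defined at the start of this section, and first identify it with the one in the statement.

\smallskip
\noindent\textbf{Step 1: $\T_W$ acts smoothly.}
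The map $f\times A$ is an Anosov diffeomorphism of $M\times\T_W$. It commutes with the H\"older homeomorphism $g(p,w)=(\tau_w(p),w)$. We verify the hypothesis of Proposition \ref{bootstrap} for the product of $\mu$ and Haar measure.

For almost every $(x,w)$ we have $P^s(x+w)=P^s(x)$. By \eqref{transl} and continuity, this space is preserved by all translations in $W^s$. Let $\varphi_1,\dots,\varphi_m$ be a basis of $\cP^s(h(x))$. For $\varphi\in\cP^s(h(x+w))$ we can then write
\[
\varphi\big(\tau_{w+w'}(p)\big)=\sum_ic_i(w')\varphi_i(p)\qquad(p\in\cW^s(h(x)),\ w'\in W^s).
\]
The $c_i$ are matrix coefficients of a continuous finite-dimensional representation of $W^s$, so they are smooth. Almost surely the functions $\varphi$ include local coordinates at $h(x+w)$. Hence $g$ is smooth near $(h(x),w)$ along the stable leaf of $f\times A$. The same holds along the unstable leaf. So $g$ is smooth, and so is the action of $\T_W$.

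Conversely, suppose that $\T_{W'}$ acts smoothly. Since $f\tau_wf^{-1}=\tau_{Aw}$, we may replace $W'$ by the sum of the spaces $A^iW'$ and assume that it is $A$-invariant. For $w\in\T_{W'}$, the maps $f^n\tau_wf^{-n}=\tau_{A^nw}$, $n\in\Z$, are then bounded in every $C^r$ norm. Proposition \ref{spaces}(2), applied to $\tau_{\pm w}$, shows that $P^s$ and $P^u$ are $W'$-invariant. Thus $W'\subset W$.

\smallskip
\noindent\textbf{Step 2: the formula for $\Lambda_W$.}
Consider the group of characters $\xi$ of $\T^d$ for which $\xi\circ h^{-1}$ is smooth. It is saturated, because a continuous root of a smooth circle-valued map is smooth. So it consists of all characters that vanish on a certain rational subspace, and this subspace is $E$.

Let $C$ be an integer matrix with $C\R^d\subset W$. Then
\[
h(I+C)h^{-1}(p)=\tau_{Ch^{-1}(p)}(p).
\]
The action of $\T_W$ is smooth and free, so $(p,w)\mapsto(p,\tau_w(p))$ is a smooth embedding of $M\times\T_W$ in $M\times M$. Hence $h(I+C)h^{-1}$ is smooth if and only if $C\circ h^{-1}$ is smooth, that is, if and only if $CE=0$. The set on the right side of (1) is closed under inversion, so (1) follows.

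\smallskip
\noindent\textbf{Step 3: the structure of $\Lambda_W$.}
Let $\mathcal C$ be the algebra of rational matrices commuting with $A$, and let
\[
\mathcal A=\{C\in\mathcal C:CE=0,\ C\R^d\subset W\}.
\]
This is an algebra, possibly without unit, and $\mathcal A\,\mathcal C\mathcal A\subset\mathcal A$. By Wedderburn's principal theorem, $\mathcal A=\mathcal S\oplus\mathcal R$, where $\mathcal S$ is a semisimple subalgebra and $\mathcal R$ is the radical. Let $\varepsilon$ be the unit of $\mathcal S$. Then $\varepsilon\mathcal A\varepsilon=\varepsilon\mathcal C\varepsilon$ is the endomorphism algebra of the $\Q[A]$-module $\varepsilon\Q^d$, and $\mathcal S$ is its quotient by its radical. Hence
\[
\mathcal S\cong\prod_jM_{r_j}\big(\Q[t]/(q_j)\big),
\]
where $r_j$ is the multiplicity of the elementary divisor $q_j^{s_j}$ in $\varepsilon\Q^d$. This module is a direct summand of $\Q^d$, so $r_j\le m_j$.

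The invertible elements of $I+\mathcal A$ are the rational points of a $\Q$-group. It is the semidirect product of the unit group of $\mathcal S$ and the unipotent normal subgroup $I+\mathcal R$. By Step 2, its group of integer points is $\Lambda_W$. Part (2) now follows from Theorem \ref{bhc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alternative}]
If every $r_j\le1$, then $\Lambda_W$ is virtually polycyclic, and by Theorem \ref{main} so is $\cZ(f)$. If some $r_j\ge2$, then $\Delta$ contains a finite-index subgroup of $\SL_2(\cO_j)$.
\end{proof}

\end{document}
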